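# Amortized exact quantum query complexity of Boolean functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deterministic, randomized and bounded-error quantum query complexity all satisfy direct sum theorems: $k$ independent instances of a function cost about $k$ times as much as one. We show that exact ($\mathsf Q_E$) and zero-error ($\mathsf Q_0$) quantum query complexity do not, and we determine the amortized cost of exact computation.

For every Boolean (possibly partial) function, the exact quantum query cost per instance equals the multiplicative adversary bound at error zero, up to a universal constant. A single instance can cost much more. We give partial functions with $\mathsf Q_0(f)=\Omega(m)$ for which $k$ instances are computed exactly with $O(m+k)$ queries. We also give total functions whose exact complexity is nearly quadratic in their amortized complexity. Hence the multiplicative adversary method is not tight for every error, which answers a question of Magnin and Roland. Direct sum also fails exponentially for exact quantum communication.

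## 1 Introduction

The direct sum question asks whether solving many independent instances of a problem together is cheaper than solving them one at a time. In the query model the answer is usually no. This is known for deterministic and randomized algorithms [JKS10]. For bounded-error quantum algorithms it follows from the tightness of the adversary bound [Rei11], and even a strong direct product theorem holds [LR13].

For quantum algorithms that never err, no tight adversary bound is known. The natural candidate is the multiplicative adversary bound [Špa08, LR13]. It subsumes both the additive adversary bound [AMRR11] and the polynomial method [MR13], and it scales linearly with the number of instances. Magnin and Roland [MR13, Section 6] ask whether it is tight for every error. Tightness at error zero would give a direct sum theorem for $\mathsf Q_E$.

We answer both questions negatively, and we identify what the bound does measure: the cost per instance of solving many instances exactly.

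### 1.1 Amortized complexity and the multiplicative adversary bound

Throughout, $f:\mathcal D\subseteq\{0,1\}^n\to\{0,1\}$ is nonconstant. We write $\sigma_f=(-1)^f$ and $z_i(x)=(-1)^{x_i}$.

**Definition 1** (amortized exact complexity). Let $f^k:\mathcal D^k\to\{0,1\}^k$ evaluate $f$ on $k$ inputs, and let $f^{\oplus k}$ be the parity of these values. Define
$$\overline{\mathsf Q}_E(f):=\lim_{k\to\infty}\mathsf Q_E(f^k)/k=\inf_k \mathsf Q_E(f^k)/k.$$
The limit exists and equals the infimum by subadditivity.

For a positive definite matrix $W$ indexed by a finite set, let $|v|_W=(v^*Wv)^{1/2}$. For a function $g$ on that set, let $\|g\|_W$ be the operator norm, with respect to $|\cdot|_W$, of pointwise multiplication by $g$.

**Definition 2** (multiplicative adversary bound). A matrix $W\succ0$ indexed by $\mathcal D$ is *$t$-admissible* if $\|z_i\|_W\le e^t$ for all $i$. Define
$$\phi_f(t):=\sup_{W\ t\text{-admissible}}\ln\|\sigma_f\|_W,\qquad \mathsf{MADV}(f):=\sup_{t>0}\frac{\phi_f(t)}t .$$

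By Lemma 12, this is the bound $\mathrm{MADV}_0$ of [MR13] for computing $f$ in the phase.

### 1.2 Our contributions

#### 1.2.1 Characterization of amortized complexity

**Theorem 3** (amortized exact complexity). *For every Boolean (possibly partial) function $f$ on $n$ bits,*
$$\overline{\mathsf Q}_E(f)=\Theta(\mathsf{MADV}(f)).$$
*More precisely, $\frac k2\mathsf{MADV}(f)\le \mathsf Q_E(f^{\oplus k})\le \mathsf Q_E(f^k)$ for all $k$, and $\mathsf Q_E(f^k)=O(k\,\mathsf{MADV}(f))$ for $k\ge n^{26}$. The constants are universal.*

Each $t$ yields an exact expansion of $\sigma_f$ into amplitudes of query algorithms. For small $t$ the coefficients are small, but some terms use many queries. For large $t$ the expensive terms are suppressed, but the coefficients are large. Our algorithm chooses $t$ for the next block of instances according to how far the earlier blocks have overrun their query budget.

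#### 1.2.2 Failure of direct sum

We always have $\mathsf Q_E(f^k)\ge\max\{\mathsf Q_E(f),k/2\}$. For partial functions, this trivial bound can be tight.

**Theorem 4** ($m$ instances for the price of one). *For every power of two $m\ge4$ there is a partial Boolean function $f$ with $\mathsf Q_E(f)\ge\mathsf Q_0(f)=\Omega(m)$ and*
$$\mathsf Q_0(f^k)\le\mathsf Q_E(f^k)=O(m+k)\quad\text{for all }k.$$

Direct sum also fails without a promise.

**Theorem 5** (total functions). *For every $\varepsilon>0$ there are total Boolean functions $f$ with arbitrarily large $\mathsf Q_E(f)$ such that*
$$\mathsf Q_E(f)\ge\max\{\overline{\mathsf Q}_E(f),\mathsf{MADV}(f)\}^{2-\varepsilon}.$$

This answers the question of [MR13]. Since $\deg(f)\le\mathsf{MADV}(f)$, an exponent above $2$ would give a superquadratic separation between deterministic query complexity and degree. To our knowledge, none is known.

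#### 1.2.3 Linear versus polylogarithmic cost

**Theorem 6.**

1. *There are partial functions $g$ on $n$ bits with $\mathsf Q_0(g)=\Omega(n)$ and $\overline{\mathsf Q}_E(g)=O(\log^2n)$.*
2. *There are partial two-party functions on $O(n)$ bits that need $\Omega(n)$ qubits of zero-error quantum communication, even with prior entanglement, and whose amortized exact quantum communication cost is $O(\log^3n)$, without entanglement.*

### 1.3 Key properties of query amplitudes

A query is $O_x=\sum_{i=0}^nz_i(x)|i\rangle\langle i|\otimes I$, where $z_0=1$. Let $\mathcal A_j$ be the set of scalar functions
$$x\mapsto K_jO_xK_{j-1}\cdots O_xK_0$$
on the domain, where the $K_i$ are input-independent matrices of norm at most one. By unitary dilation, these are exactly the amplitudes $\langle0|U_x|0\rangle$ of $j$-query circuits. For $S\subseteq[k]$, write $\sigma_S=\prod_{i\in S}\sigma_f(x^{(i)})$, a function on $\mathcal D^k$.

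**Lemma 7** (amplitude toolbox).

1. *$\mathcal A_j\subseteq\mathcal A_{j+1}$ and $\mathcal A_i\mathcal A_j\subseteq\mathcal A_{i+j}$. If $a_1,\dots,a_r\in\mathcal A_j$, then $\sum c_la_l\in(\sum|c_l|)\mathcal A_j$.*
2. *If a $j$-query algorithm outputs a number of modulus at most one, its expected output is in $\mathcal A_{2j}$. In particular, every function of $j$ input bits that is bounded by one is in $\mathcal A_{2j}$.*
3. *If $a\in\mathcal A_j$ is real, then $3a-4a^3\in\mathcal A_{3j}$.*
4. *If $a\in\mathcal A_j$ and $W$ is $t$-admissible, then $\|a\|_W\le e^{tj}$.*
5. *If $\sigma_S\in\Lambda\mathcal A_j$ for every $S\subseteq[k]$, then $\mathsf Q_E(f^k)=O(\Lambda j)$.*

These properties are standard. We prove them in Section 3.1.

### 1.4 Related work

The closest results concern composition. Pednekar and Podder [PP26] showed that $\mathsf Q_E$ does not compose multiplicatively. Chiruvella, Kayal, Mittal, Paraashar and Saurabh [CKM+26] proved that, for total functions with $g$ on $n$ bits,
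$$\mathsf Q_E(h\circ g)=O\big(n\deg(h)+\mathsf Q_E(h)\,\mathsf Q(g)\log(4\deg h)\big).$$
They also showed that the growth rate of $\mathsf Q_E$ under recursive composition is the larger of the degree and the additive adversary bound.

Both papers correct an approximate computation by a linear combination of amplitudes and then amplify exactly. We use this technique too. The savings in their composition bounds come from an outer function whose degree is below its exact complexity. When $h$ is the parity of $k$ bits, the displayed bound is $nk$, so it gives no saving for independent instances.

Kayal, Laplante, Larroque, Prūsis and Vihrovs [KLL+26] use exact amplitude amplification to make zero-error certification of a known input exact. They also bound $\mathsf Q_0$ from below by the degree of bounded polynomials that vanish on one side of the function. Our zero-error lower bounds are of this form.

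The expansion in Lemma 13 is a finite version of Agler's realization formula [Agl90], and is close to the transducers of [BJY24]. Our total function combines the cheat sheets and recursive certificates of [ABK16] with the pseudo-solutions of random parity equations from [Gri01, Sch08]. In deterministic communication, a gap of $\Theta(\log n)$ versus amortized $O(1)$ for a partial function appears in [FKNN95].

## 2 Preliminaries

### 2.1 Query measures

$\mathsf Q$ denotes quantum query complexity with error $1/3$, and $\mathsf Q_E$ with error $0$. A $\mathsf Q_0$ algorithm never gives a wrong answer, but may abstain with probability at most $1/2$. We write $\mathsf C$ for certificate complexity and $\mathsf{ADV}^\pm$ for the additive adversary bound with negative weights.

Functions in $\mathcal A_j$ are polynomials of degree at most $j$. Each output probability of a $j$-query algorithm is a polynomial of degree at most $2j$, with values in $[0,1]$ on the whole cube [BBC+01].

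### 2.2 Known results

**Fact 8** (adversary bounds). $\mathsf Q(f)=\Theta(\mathsf{ADV}^\pm(f))$ [HLŠ07, Rei11], and $\mathsf{ADV}^\pm(f)=O(\mathsf{MADV}(f))$ [AMRR11, LR13]. The $h$-fold composition of a total function $g$ satisfies $\mathsf{ADV}^\pm(g^{\circ h})\ge\mathsf{ADV}^\pm(g)^h$ [HLŠ07].

**Fact 9** (many instances with error). $\mathsf Q(f^k)=O(k\mathsf Q(f))$ [BNRW07]. Computing $f^k$ with worst-case success probability $0.9^k$ requires $\Omega(k\mathsf Q(f))$ queries [LR13].

**Fact 10** (exact amplitude amplification [BHMT02]). Suppose a circuit prepares a state whose projection onto a fixed subspace has known norm $1/\Lambda$. Then $O(\Lambda)$ uses of the circuit and its inverse prepare the normalized projection exactly, up to a phase.

**Fact 11** ([NW99]). Let $m$ be even, and let the polynomial $p$ map $\{0,1\}^{m+1}$ into $[-\frac1{20},\frac{21}{20}]$. If $p\le\frac1{20}$ on one of the two middle Hamming levels and $p\ge\frac9{20}$ on the other, then $\deg p=\Omega(m)$.

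This is the Nayak–Wu bound with error $3/10$, applied to $p+1/4$.

## 3 Characterization of amortized exact complexity

### 3.1 General properties

*Proof of Lemma 7.*

(1) Pad with queries to index $0$ for the inclusion, and concatenate for products. For a linear combination, run the circuits under the control of a register prepared with amplitudes proportional to $\sqrt{|c_l|}$, apply the phases of the $c_l$, and undo the preparation.

(2) Run the algorithm, multiply by its output, and run it backwards.

(3) If $a=\langle0|U|0\rangle$ and $R=2|0\rangle\langle0|-I$, then $\langle0|URU^\dagger RU|0\rangle=4|a|^2a-3a$.

(4) Tensor $(\mathbb C^{\mathcal D},|\cdot|_W)$ with the workspace. Each $I\otimes K_i$ has norm at most one. A query is an orthogonal direct sum of multiplications by the $z_i$, so it has norm at most $e^t$.

(5) Prepare the uniform superposition over $S$. Controlled on $S$, run a circuit with amplitude $\sigma_S/\Lambda$. The component with workspace $|0\rangle$ is $\Lambda^{-1}2^{-k/2}\sum_S\sigma_S|S\rangle|0\rangle$, which has norm $1/\Lambda$ on every input. Apply Fact 10, then a Hadamard transform, and measure. ∎

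Let $Z_i=\operatorname{diag}(z_i)$, and let $\mathbf 1$ be the all-ones vector.

**Lemma 12** (semidefinite form). *For $t>0$,*
$$e^{2\phi_f(t)}=\sup\{\sigma_f^*W\sigma_f:\ W\succeq0,\ \mathbf1^*W\mathbf1=1,\ Z_iWZ_i\preceq e^{2t}W\ \forall i\}.\tag{1}$$
*Moreover, $\|\sigma_S\|_W\le e^{|S|\phi_f(t)}$ for every $t$-admissible $W$ on $\mathcal D^k$.*

*Proof.* Let $\mu$ be the right side of (1). If $W$ is feasible, then $W+\delta I$ is $t$-admissible for every $\delta>0$. Letting $\delta\to0$ gives $\mu\le e^{2\phi_f(t)}$.

Now let $W$ be $t$-admissible on $\mathcal D^k$, let $\pi:\mathcal D^k\to\mathcal D$ select one instance, and let $|v|_W=1$. The quadratic form $a\mapsto|(a\circ\pi)v|_W^2$ on $\mathbb C^{\mathcal D}$ is feasible in (1). Hence $\|\sigma_f\circ\pi\|_W^2\le\mu$. Taking $k=1$ proves (1). Submultiplicativity of the operator norm gives the last claim. ∎

Program (1) is the one in [MR13], with $c=e^{2t}$ and target Gram matrix $\sigma_f\sigma_f^*$. Their other target, $(\mathbf{11}^*+\sigma_f\sigma_f^*)/2$, gives no larger a value. By Lemma 7(2,4), $\phi_f(t)\le2nt$.

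**Lemma 13** (expansion). *For every $t>0$ there are $a_j\in\mathcal A_j$ such that, on $\mathcal D$,*
$$\sigma_f=e^{\phi_f(t)}\sum_{j\ge0}e^{-tj}a_j.$$

*Proof.* Program (1) has finite value $\mu=e^{2\phi_f(t)}$, and $I/|\mathcal D|$ is strictly feasible. By semidefinite duality, there are $X_i\succeq0$ with
$$\mu\mathbf{11}^*+\sum_iZ_iX_iZ_i\ \succeq\ \sigma_f\sigma_f^*+e^{2t}\sum_iX_i.$$
Write $X_i$ as the Gram matrix of vectors $v_{x,i}$, and put $v_x=\sum_i|i\rangle\otimes v_{x,i}$. The inequality says that the Gram matrix of the vectors $\sqrt\mu\oplus O_xv_x$ dominates that of the vectors $\sigma_f(x)\oplus e^tv_x$. So a single matrix $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&K\end{smallmatrix}\right)$ of norm at most one maps the first family to the second.

Its second row gives $e^tv_x=\sqrt\mu\,\gamma+KO_xv_x$. Solve for $v_x$ by a geometric series and substitute into the first row:
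$$\sigma_f(x)=\sqrt\mu\Big(\alpha+\sum_{j\ge1}e^{-tj}\beta O_x(KO_x)^{j-1}\gamma\Big).\qquad∎$$

For total functions, the degree bound in the next corollary is due to [MR13].

**Corollary 14.** *Let $M=\mathsf{MADV}(f)$. Then $M\ge1$, and $\sigma_f\in\Lambda_0\mathcal A_{\lfloor M\rfloor}$ for $\Lambda_0=2^n(2^n)!$.*

*Proof.* In Lemma 13, the terms with $j>M$ contribute at most $\sum_{j>M}e^{-t(j-M)}$, which tends to zero as $t\to\infty$. So $\sigma_f$ lies in the span, on $\mathcal D$, of the products of at most $\lfloor M\rfloor$ functions $z_i$. As $f$ is nonconstant, $M\ge1$.

Choose a basis among these products. The coefficients of $\sigma_f$ solve a nonsingular system of at most $2^n$ equations whose entries and right-hand sides are $\pm1$. By Cramer's rule, each has modulus at most $(2^n)!$. ∎

### 3.2 Combining expansions under a query budget

The next lemma turns exponential bounds on the number of queries into a worst-case bound, without introducing any error.

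**Lemma 15** (scheduling). *Let $B,L,N$ be positive integers with $N\ge4B$, and let $\Lambda\ge e$. Suppose that each function $g$ among $g_1,\dots,g_L$ satisfies:*

- *(a) for every $t\ge1/(LB)$ there is a decomposition $g=\sum_{j=0}^N\lambda_ja_j$ with $a_j\in\mathcal A_j$, $\lambda_j\ge0$ and $\sum_j\lambda_je^{tj}\le e^{Bt}$;*
- *(b) $g\in\Lambda\mathcal A_B$.*

*Then $g_1\cdots g_L\in e^4\mathcal A_J$, where $J=\lfloor4BL+N+N\log_2(L\ln\Lambda)\rfloor$.*

*Proof.* Put
$$\Phi(s)=\frac1{LB}\int_0^s2^{u/N}\,du\quad(s\in\mathbb R),\qquad s^*=N\log_2(L\ln\Lambda).$$
We expand the product one factor at a time. Every partial term carries a *debt* $s\ge0$, initially zero, which determines how we expand its next factor.

- If $s<s^*$, use decomposition (a) with $t=2\Phi'(s)$.
- If $s\ge s^*$, use the one-term decomposition (b), with $j=B$ and $\lambda_B=\Lambda$.

The term that picks $a_j$ receives debt $\max\{0,s+j-4B\}$. Each step is an exact identity, and none of the choices depends on the input.

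We claim that in both cases
$$\sum_j\lambda_je^{\Phi(s+j-4B)}\le e^{\Phi(s)}.\tag{2}$$
In the first case, $t/4\le\Phi'\le t$ on $[s-N,s+N]$. Moving down by $4B$ and then up by $j$ gives $\Phi(s+j-4B)\le\Phi(s)-Bt+jt$, so (2) follows from (a). In the second case,
$$\Phi(s)-\Phi(s-3B)\ge3B\,\Phi'(s^*-N)=\tfrac32\ln\Lambda,$$
which again gives (2).

Replacing a negative value of $s+j-4B$ by zero increases $\Phi$ by at most $4/L$. Hence the sum over all terms of (coefficient) $\times\,e^{\Phi(\text{debt})}$ grows by a factor of at most $e^{4/L}$ per step. Since $\Phi\ge0$ on debts, the final coefficients sum to at most $e^4$.

A debt can increase only when it is below $s^*$, and then by at most $N$. So it never exceeds $s^*+N$. The number of queries in a final term is at most $4BL$ plus its debt, hence at most $J$. Lemma 7(1) completes the proof. ∎

For very small $t$, Lemma 13 does not give hypothesis (a), because of the factor $\sum_je^{-tj}$. In that range we use the following error reduction, proved in Appendix A.

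**Lemma 16.** *For large $n$ and $m=n^{13}$, the function $f^m$ can be computed with $O(m\mathsf Q(f))$ queries and error at most $\delta=\exp(-\Omega(n^8))$.*

### 3.3 Proof of Theorem 3

Let $M=\mathsf{MADV}(f)$, so $1\le M\le2n$.

**Lower bound.** If $W$ is $t$-admissible, so is $W^{\otimes k}$. By Lemma 7(2,4),
$$\|\sigma_f\|_W^k=\|\sigma_{[k]}\|_{W^{\otimes k}}\le e^{2t\,\mathsf Q_E(f^{\oplus k})}.$$
Hence $kM\le2\mathsf Q_E(f^{\oplus k})$.

**Upper bound.** We may assume that $n$ exceeds a large absolute constant, since otherwise we can read the whole input. Let $m=L=n^{13}$. Choose an integer $B_0=O(mM)$ that is at least $3mM$ and at least twice the query count in Lemma 16. This is possible by Fact 8. Put
$$B=2B_0,\qquad N=\max\{2mn,4B\}=O(mn),\qquad\Lambda=\Lambda_0^m.$$
We check the hypotheses of Lemma 15 for $g=\sigma_S$ on $\mathcal D^m$, for any $S\subseteq[m]$. Hypothesis (b) follows from Corollary 14. For (a) there are two ranges.

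*Case $t\ge m^{-1/2}$.* Apply Lemma 13 to the sign function $g$ with parameter $2t$. By Lemma 12, its prefactor is at most $e^{2mMt}$. Every function on $\mathcal D^m$ bounded by one lies in $\mathcal A_N$, so we can merge all terms with $j\ge N$ into one term of index $N$. The resulting decomposition satisfies
$$\sum_j\lambda_je^{tj}\le\frac{e^{2mMt}}{1-e^{-t}}\le e^{2mMt}\Big(1+\frac1t\Big)\le e^{2mMt+mt}\le e^{Bt}.$$

*Case $1/(LB)\le t<m^{-1/2}$.* Lemmas 16 and 7(2) give $P\in\mathcal A_{B_0}$ with $|g-P|\le2\delta$, and so $g-P\in2\delta\mathcal A_N$. Since $Nt=O(n^{7.5})$, we have $2\delta e^{Nt}\le1/(2L)\le B_0t$. The decomposition $g=P+(g-P)$ therefore satisfies
$$\sum_j\lambda_je^{tj}\le e^{B_0t}+B_0t\le e^{Bt}.$$

Now split $k_0=mL=n^{26}$ instances into $L$ blocks of size $m$. For every $S\subseteq[k_0]$, the function $\sigma_S$ is a product of $L$ functions of the kind just considered. We have $\log_2(L\ln\Lambda)=O(n)$, so Lemma 15 gives $\sigma_S\in e^4\mathcal A_J$ with
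$$J=O(m^2M+mn^2)=O(k_0M).$$
Lemma 7(5) yields $\mathsf Q_E(f^{k_0})=O(k_0M)$. For $k\ge k_0$, use $\lceil k/k_0\rceil$ batches. ∎

## 4 Separations for partial functions

In this section $m$ is even. For $x\in\{0,1\}^{m+1}$, put $s(x)=\sum_i(-1)^{x_i}$. Under the promise $s(x)=\pm1$, the sign $s(x)$ is hard to compute by Fact 11, although $s\in(m+1)\mathcal A_1$. We attach a hint that reveals $s(x)$ to a bounded-error algorithm but is useless to a short zero-error algorithm.

### 4.1 Many instances for the price of one

*Proof of Theorem 4.* Let $m=2^\ell$. Let $R$ be the least number of the form $2^b-1$ with $R\ge5(m+1)^{m+1}$. The input has three parts:

- a string $x\in\{0,1\}^{m+1}$;
- integers $u_1,\dots,u_{4m}\in\{0,\dots,R\}$, written in binary;
- bits $w_v$ indexed by $v\in\mathbb F_2^\ell$.

Read $j(w)=\sum_vw_vv\in\mathbb F_2^\ell$ as an integer in $\{0,\dots,m-1\}$. The promise is
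$$s(x)=\pm1\quad\text{and}\quad\sum_iu_i=(2+s(x))mR+j(w).$$
Define $f$ by $\sigma_f=s(x)$.

**Upper bound.** The function $a=\frac1{2mR}\sum_iu_i-1$ is a linear combination of the signs of the bits of $u$, with coefficients of total modulus one. So $a\in\mathcal A_1$ and $P=3a-4a^3\in\mathcal A_3$.

On the domain, $a=s(x)/2+j(w)/(2mR)$. The polynomial $3a-4a^3$ maps $\pm1/2$ to $\pm1$ and is $9$-Lipschitz on $[-1,1]$. Thus $E=\sigma_f-P$ satisfies $|E|\le5/R$. Moreover, $E$ is determined by the $2m+1$ bits of $x$ and $w$. Hence $E\in\frac5R\mathcal A_{4m+2}$.

For any $r\le m$ instances, indicated by subscripts,
$$\sigma_1\cdots\sigma_r=P_1\cdots P_r+\sum_{i=1}^rP_1\cdots P_{i-1}E_i\,\sigma_{i+1}\cdots\sigma_r.$$
Since $\sigma_f\in(m+1)\mathcal A_1$, each term of the sum lies in $\frac5R(m+1)^m\mathcal A_{7m+2}$. By the choice of $R$, the whole expression lies in $2\mathcal A_{7m+2}$. Lemma 7(5) gives $\mathsf Q_E(f^m)=O(m)$, and batching gives $\mathsf Q_E(f^k)=O(m+k)$.

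**Lower bound.** Consider a zero-error algorithm with $T$ queries. We may assume $d:=2T<m/2$. Let $p(x,u,w)$ be the probability that it answers "$\sigma_f=+1$", and let $\bar p(x,u)$ be the average of $p$ over all $w$.

Every nonzero word orthogonal to the kernel of the linear map $j$ has weight $m/2$. So each nonconstant character of degree below $m/2$ averages to zero on every fiber of $j$. Thus $\bar p$ is also the average of $p$ over any single fiber. If $s(x)=-1$, it follows that
$$\bar p(x,u)=0\quad\text{whenever}\quad mR\le\sum_iu_i<mR+m.$$

We extend this to all $u$ with $\sum u_i\ge mR$, by induction on the sum. Suppose the sum is at least $mR+m$. Then at least $m\ge d+1$ of the $u_i$ are positive. Choose $d+1$ of them, and take the mixed finite difference of $\bar p$ obtained by decreasing each by one. This difference is zero, since every monomial misses the bits of one of these integers. All its points other than $u$ have a smaller sum that is still at least $mR$. So $\bar p(x,u)=0$.

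Fix $u^*$ with sum $3mR$. The polynomial $\bar p(\cdot,u^*)$ takes values in $[0,1]$ and vanishes when $s(x)=-1$. It is at least $1/2$ when $s(x)=1$, by averaging over the fiber $j(w)=0$. Fact 11 gives $d=\Omega(m)$. ∎

### 4.2 Upper bounds on the multiplicative adversary bound

The remaining separations use Theorem 3, so we need ways to bound $\phi_f$ from above. Fix $W\succ0$. For a Boolean function $h$, put $\theta(h)=\ln\|(-1)^h\|_W\ge0$. Negating $h$ does not change $\theta(h)$.

**Lemma 17.**

1. *If $h$ equals $h_0$ where $b=0$ and $h_1$ where $b=1$, then $\theta(h)\le\theta(b)+\max_i\theta(h_i)$. In particular, if $W$ is $t$-admissible, a decision tree of depth $d$ has $\theta\le dt$.*
2. *If $h$ is the AND or the OR of $h_1,\dots,h_N$, then $\cosh\theta(h)\le\prod_i\cosh\theta(h_i)$.*
3. *Let $h=\bigvee_{i=1}^Nh_i$, where at every point either none or at least half of the $h_i$ equal $1$. If $\theta(h_i)\le\tau$ for all $i$ and $\lceil\log_2(N+1)\rceil\sinh\tau\le\frac14$, then $\theta(h)\le4\tau$.*

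*Proof.* Norms, adjoints and orthogonality refer to $W$. Multiplication by a nonzero Boolean function $p$ is idempotent. With respect to its range and the orthogonal complement, it has the form $\left(\begin{smallmatrix}I&A\\0&0\end{smallmatrix}\right)$. A singular value decomposition of $A$ reduces this to blocks of size at most two, and gives $\|1-2p\|=\|A\|+\sqrt{1+\|A\|^2}$. Therefore
$$\|p-p^\dagger\|=\|A\|=\sinh\theta(p),\qquad\|p\|=\cosh\theta(p).\tag{3}$$

(1) Define another norm by
$$[v]^2=|bv|^2+|(1-b)v|^2=\tfrac12\big(|v|^2+|(-1)^bv|^2\big).$$
The ratio $[v]^2/|v|^2$ lies between the two numbers $(1+e^{\pm2\theta(b)})/2$, whose quotient is $e^{2\theta(b)}$. In the new norm, multiplication by $(-1)^h$ has norm at most $\max_ie^{\theta(h_i)}$. Converting back proves the claim.

(2) For AND, use (3) and submultiplicativity. For OR, negate.

(3) Assume $h$ is nonconstant. Let $a=\frac1N\sum h_i$, so that $\|a-a^\dagger\|\le\sinh\tau$ by equation (3). Let $V_j$ be the space of functions supported on $\{a\le j/N\}$, with $V_{-1}=0$. Let $\Pi_j$ project orthogonally onto $V_j\ominus V_{j-1}$. Since $(a-j/N)V_j\subseteq V_{j-1}$, the operator $a$ is block upper triangular:
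$$a=\sum_j\frac jN\Pi_j+U,\qquad U=\sum_{i<j}\Pi_i(a-a^\dagger)\Pi_j.$$

We bound $U$ by the usual dyadic argument for triangular truncation [KP70]. Group the pairs $i<j$ by the most significant bit in which they differ. Each group contributes a sum of blocks of $a-a^\dagger$ with mutually orthogonal domains and mutually orthogonal ranges. Hence $\|U\|\le\lceil\log_2(N+1)\rceil\sinh\tau\le\frac14$.

With respect to $V_0\oplus V_0^\perp$, write
$$a=\begin{pmatrix}0&U_0\\0&a'\end{pmatrix},\qquad1-h=\begin{pmatrix}I&A\\0&0\end{pmatrix}.$$
Here $\|U_0\|\le\sinh\tau$. Since $\Pi_j=0$ for $0<j<N/2$, the operator $a'$ is within $1/4$ of a Hermitian operator that is at least $1/2$. So $\|a'^{-1}\|\le4$. The identity $(1-h)a=0$ gives $A=-U_0a'^{-1}$. Thus $\sinh\theta(h)\le4\sinh\tau\le\sinh4\tau$. ∎

### 4.3 Linear versus polylogarithmic cost

Let $n=2m+1$. For $x\in\{0,1\}^{m+1}$ and $y\in\{0,1\}^m$, define the partial function
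$$g(x,y)=\begin{cases}0&\text{if }s(x)=1\text{ and }y=0^m,\\1&\text{if }s(x)=-1\text{ and }|y|\ge m/2.\end{cases}$$

**Lemma 18.** *Let $p:\{0,1\}^n\to[0,1]$ vanish on $g^{-1}(1)$ and be at least $1/2$ on $g^{-1}(0)$. Every polynomial $q$ with $|q-p|\le\eta:=4^{-m}/20$ on the cube has degree at least $\kappa m$, for an absolute constant $\kappa>0$.*

*Proof.* Assume $\deg q\le m/2$. Fix $x$ with $s(x)=-1$, and write $q(x,\cdot)$ as a multilinear polynomial in the variables $1-y_i$. By Möbius inversion, each nonzero coefficient is a signed sum of at most $2^m$ values at points with $|y|\ge m/2$. Hence $|q(x,0^m)|\le4^m\eta=1/20$. Now Fact 11 applies to $q(\cdot,0^m)$. ∎

*Proof of Theorem 6.*

**Queries.** For the lower bound, apply Lemma 18 to the probability of answering $0$.

For the upper bound, note that $g=\bigvee_iy_i$ on its domain. Lemma 17(3) gives $\phi_g(t)\le4t$ for $t\le c_0/\log m$, where $c_0>0$ is a small constant. For larger $t$, the identity $\sigma_g=s(x)$ gives $\phi_g(t)\le\ln(m+1)+t=O(t\log^2m)$. So $\mathsf{MADV}(g)=O(\log^2n)$, and Theorem 3 applies.

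**Communication.** Replace each bit of $g$ by the gadget
$$\gamma(u,v)=u_0\oplus v_0\oplus\bigoplus_{j=1}^bu_jv_j,$$
where Alice holds $u$, Bob holds $v$, and $b$ is a large constant. For $k=n^{26}$ instances, each query is simulated exactly with $O(\log(kn))=O(\log n)$ qubits [BCW98]. Theorem 3 gives amortized cost $O(\log^3n)$.

For the lower bound, suppose a zero-error protocol uses at most $m$ qubits. By [LS09], even with entanglement, its probability of answering $0$ has the form $P(u,v)=\langle\alpha_u,\beta_v\rangle$ with $\max_u\|\alpha_u\|\max_v\|\beta_v\|\le2^{O(m)}$. Let $p(z)$ be the average of $P$ over the inputs whose gadgets evaluate to $z\in\{0,1\}^n$. Then $p$ satisfies the hypothesis of Lemma 18.

The gadget is balanced, and the spectral norm of its sign matrix divided by its dimension is $2^{-b/2}$. Therefore
$$|\hat p(S)|=\Big|\mathbb E_{u,v}\,P(u,v)\prod_{i\in S}(-1)^{\gamma(u^{(i)},v^{(i)})}\Big|\le2^{O(m)-b|S|/2}.$$
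For large enough $b$, the coefficients with $|S|\ge\kappa m$ have total modulus at most $\eta$. Deleting them gives a polynomial that contradicts Lemma 18. ∎

## 5 Separation for total functions

We now prove Theorem 5. We take a cheat sheet function and guard each cell by parity equations. On every input, only a few cells pass their guards, and this makes $\mathsf{MADV}$ small. However, a short exact algorithm can also be run on a pseudo-solution that passes all the guards. It must then solve the unguarded problem.

Fix $0<\varepsilon<1$. Constants in this section may depend on $\varepsilon$.

### 5.1 The function

**The cheat sheet.** By [ABK16, Theorem 3], there are total functions with $\mathsf Q=\widetilde\Omega(\mathsf C^2)$. Using Fact 8, fix a total function $g_0$ with $C_0:=\mathsf C(g_0)\ge2$ and $\mathsf{ADV}^\pm(g_0)\ge C_0^{2-\varepsilon/2}$. For large $h$, put $g=g_0^{\circ h}$ and $d=C_0^h$. Then $\mathsf Q(g)=\Omega(d^{2-\varepsilon/2})$.

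A *proof* that $g(x)=b$ is a labelling of the internal vertices of the complete $C_0$-ary tree of depth $h$ by strings of constant length. The root claims that the top gate of $g$ has value $b$. At a vertex claiming value $b'$ for a gate, the label selects, through a fixed surjection, a $b'$-certificate of $g_0$ with exactly $C_0$ positions. Its $C_0$ literals become the claims of the children.

The proof is *valid* if all $d$ leaf claims, which concern input bits, are true. A valid proof exists if and only if $g(x)=b$. Each leaf claim can be found and checked with $O(\log d)$ queries.

Let $c=\lceil50\log_2d\rceil$. The string $x$ consists of $c$ inputs $x^{(1)},\dots,x^{(c)}$ to $g$, and one cell for each $\ell\in\{0,1\}^c$. A cell holds a flag bit and $c$ proofs. Let $V_\ell(x)=1$ if the flag of cell $\ell$ is set and, for each $i$, its $i$-th proof is a valid proof of $g(x^{(i)})=\ell_i$.

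Thus $V_\ell$ is an AND of $cd+1$ decision trees of depth $O(\log d)$, and at most one $V_\ell$ equals $1$. Put $G=\sum_\ell V_\ell$.

**The guards.** Call the nonempty binary strings of length at most $c$ *nodes*. Each node will have $d$ parity equations. Let $\mathcal E$ index all these equations, and put
$$w=\lceil\log_2(4|\mathcal E|)\rceil=O(\log d),\qquad r=12d^2,\qquad q=256r,\qquad K=\lceil16wq/d\rceil=O(d\log d).$$
For $y\in\{0,1\}^{wq}$, write $\chi_S(y)=\prod_{i\in S}(-1)^{y_i}$. Equation $e$ has the form $\chi_{S_e}(y)=b_e$, with $|S_e|=w$ and $b_e=\pm1$. For $I\subseteq\mathcal E$, let $S_I$ be the symmetric difference of the sets $S_e$ with $e\in I$, and let $b_I=\prod_{e\in I}b_e$.

**Lemma 19.** *For large $d$, the equations can be chosen so that:*

1. *$|S_I|\ge w|I|/2$ whenever $|I|\le r$;*
2. *for every $y$, fewer than $K$ nodes have at least $3d/4$ satisfied equations.*

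The proof is a union bound, given in Appendix B.

Let $P_\ell(y)=1$ if $y$ satisfies all $cd$ equations at the nonempty prefixes of $\ell$. Our total function is
$$f(x,y)=\sum_\ell P_\ell(y)V_\ell(x).$$

### 5.2 Lower bound for one instance

The first lemma is the cheat sheet argument of [ABK16], for our encoding.

**Lemma 20.** $\mathsf Q_E(G)=\Omega(d^{2-\varepsilon/2})$.

*Proof.* Consider an exact algorithm with $T\le d^2$ queries. Fix the $c$ inputs to $g$, and let $\ell$ be their string of values. If all cells are zero, then $G=0$. Changing only cell $\ell$ can make $G=1$.

Let $p_j$ be the probability that query $j$ addresses cell $\ell$ when all cells are zero. The final states on the two inputs are orthogonal, so the hybrid argument gives $\sqrt2\le2\sum_j\sqrt{p_j}$. Hence measuring a uniformly random query finds $\ell$ with probability at least $1/(2T^2)\ge0.9^c$. Fact 9 gives $T=\Omega(\mathsf Q(g))$. ∎

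**Lemma 21.** $\mathsf Q_E(f)\ge\min\{wd^2,\mathsf Q_E(G)\}$.

*Proof.* We first build the pseudo-solution of [Gri01, Sch08]. By Lemma 19(1), the sets $S_I$ with $|I|\le r/3$ are distinct. Define a linear functional $\widetilde{\mathbb E}$ on functions of $y$ by setting $\widetilde{\mathbb E}\chi_{S_I}=b_I$ for these $I$, and $\widetilde{\mathbb E}\chi_S=0$ for every other $S$.

The function $P_\ell$ is the average of $b_I\chi_{S_I}$ over the subsets $I$ of its $cd\le r/3$ equations. Therefore
$$\widetilde{\mathbb E}P_\ell=1\quad\text{for every }\ell.\tag{4}$$

Let $D=wd^2=wr/12$. For sets of size at most $D$, write $S\sim S'$ if $S\triangle S'=S_I$ for some $|I|\le r/3$. This relation is transitive. Indeed, suppose $I$ and $I'$ witness $S\sim S'$ and $S'\sim S''$. Then $|I\triangle I'|\le r$ and $|S_{I\triangle I'}|\le2D$, so Lemma 19(1) gives $|I\triangle I'|\le4D/w=r/3$.

Give the equivalence classes orthonormal vectors, and choose a representative $S_0$ in each class. Let $u_S$ be the vector of the class of $S$, multiplied by the sign $\widetilde{\mathbb E}\chi_{S\triangle S_0}$. Since $b_{I\triangle I'}=b_Ib_{I'}$,
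$$\langle u_S,u_{S'}\rangle=\widetilde{\mathbb E}[\chi_S\chi_{S'}]\qquad(|S|,|S'|\le D).\tag{5}$$
By (5), the map $u_S\mapsto u_{S\triangle\{i\}}$, for $|S|<D$, preserves inner products. It therefore extends to a unitary $Y_i$.

Take an exact algorithm for $f$ with $T\le D$ queries. Add a register initialized to $u_\emptyset$, and replace each query phase $(-1)^{y_i}$ by $Y_i$ acting on that register. The result is a $T$-query algorithm on $x$ alone.

Write the original state after $j$ queries as $\sum_{|S|\le j}\chi_S(y)\psi_S(x)$. By induction on $j$, the new state is $\sum_Su_S\otimes\psi_S(x)$. By (5), the new acceptance probability is $\widetilde{\mathbb E}$ applied to the original one. The original one equals $f(x,y)$ for every $y$, because the algorithm is exact and $f$ is total. By (4), the new algorithm accepts with probability
$$\sum_\ell V_\ell(x)\,\widetilde{\mathbb E}P_\ell=G(x).$$
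So it computes $G$ exactly. ∎

### 5.3 Upper bound for many instances

**Lemma 22.** $\mathsf{MADV}(f)=O(d\log^6d)$.

*Proof.* Fix a $t$-admissible $W$. Let $t^*=c_1/(d\log^5d)$, for a small constant $c_1>0$.

*Case $t\ge t^*$.* Each $P_\ell V_\ell$ has a decision tree of depth $O(d\log^2d)$. Apply the triangle inequality to $\sigma_f=1-2\sum_\ell P_\ell V_\ell$, using Lemma 17(1) and equation (3). This gives
$$\theta(f)=O(\log d+td\log^2d)=O(td\log^6d).$$

*Case $t<t^*$.* Choose $s=O(\log d)$ with $2^{c+1}(3/4)^s\le1/2$. For a seed $\rho\in[d]^s$, say that a node *passes* if its equations numbered $\rho_1,\dots,\rho_s$ hold.

Consider the following decision tree. It tests the two nodes of length one, and then the children of each node that passes. If $K$ tested nodes pass, it stops and returns the empty list. Otherwise it returns the passing nodes of length $c$ that it reached. Call the returned list $\mathcal L_\rho(y)$. The tree has depth at most $(2K+2)sw=O(d\log^3d)$. Put
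$$f_\rho=\bigvee_{\ell\in\mathcal L_\rho(y)}P_\ell V_\ell.$$

Clearly $f_\rho\le f$. For any $y$, at least half of the seeds let no node with fewer than $3d/4$ satisfied equations pass. For these seeds, Lemma 19(2) shows that the tree does not stop early, so it lists every $\ell$ with $P_\ell(y)=1$. Thus whenever $f=1$, at least half of the $f_\rho$ equal $1$.

For a fixed list of at most $K$ cells, the function $\bigvee_\ell P_\ell V_\ell$ is an OR of ANDs of decision trees. There are $O(Kcd)=O(d^2\log^2d)$ trees in all, each of depth $O(\log d)$. By Lemma 17(1,2) and $\cosh u\le e^{u^2/2}$, this function has
$$\cosh\theta\le\exp\big(O(t^2d^2\log^4d)\big).$$
The exponent is at most one, so $\theta=O(td\log^2d)$. Applying Lemma 17(1) along the tree that produces the list gives $\theta(f_\rho)=O(td\log^3d)$.

The logarithm of the number of seeds is $O(\log^2d)$. For small enough $c_1$, Lemma 17(3) therefore applies and gives $\theta(f)=O(td\log^3d)$. ∎

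*Proof of Theorem 5.* Lemmas 20 and 21 give $\mathsf Q_E(f)=\Omega(d^{2-\varepsilon/2})$. By Lemma 22 and Theorem 3, both $\mathsf{MADV}(f)$ and $\overline{\mathsf Q}_E(f)$ are $O(d\log^6d)$. Take $d$ large. ∎

## 6 Conclusion and further work

At error zero, the multiplicative adversary bound characterizes the amortized cost of a function, and this can be far below the cost of one instance.

Several questions remain. Our zero-error separations use partial functions: does direct sum hold for $\mathsf Q_0$ on total functions? Does amortized $\mathsf Q_0$ have a characterization like Theorem 3? Finally, we have not optimized the threshold $k\ge n^{26}$. Would $\widetilde O(n)$ instances suffice?

## References

- [ABK16] S. Aaronson, S. Ben-David, R. Kothari. Separations in query complexity using cheat sheets. STOC 2016. arXiv:1511.01937.
- [Agl90] J. Agler. On the representation of certain holomorphic functions defined on a polydisc. *Operator Theory: Advances and Applications* 48, 1990.
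- [AMRR11] A. Ambainis, L. Magnin, M. Roetteler, J. Roland. Symmetry-assisted adversaries for quantum state generation. CCC 2011. arXiv:1012.2112.
- [BBC+01] R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48(4), 2001.
- [BCW98] H. Buhrman, R. Cleve, A. Wigderson. Quantum vs. classical communication and computation. STOC 1998.
- [BCWZ99] H. Buhrman, R. Cleve, R. de Wolf, C. Zalka. Bounds for small-error and zero-error quantum algorithms. FOCS 1999.
- [BHMT02] G. Brassard, P. Høyer, M. Mosca, A. Tapp. Quantum amplitude amplification and estimation. *Contemporary Mathematics* 305, 2002.
- [BJY24] A. Belovs, S. Jeffery, D. Yolcu. Taming quantum time complexity. *Quantum* 8, 2024.
- [BNRW07] H. Buhrman, I. Newman, H. Röhrig, R. de Wolf. Robust polynomials and quantum algorithms. *Theory of Computing Systems* 40(4), 2007.
- [CKM+26] G. Chiruvella, C. Kayal, R. Mittal, M. Paraashar, N. Saurabh. Exact quantum algorithms for composed Boolean functions. arXiv:2611.16412.
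- [FKNN95] T. Feder, E. Kushilevitz, M. Naor, N. Nisan. Amortized communication complexity. *SIAM J. Comput.* 24(4), 1995.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoretical Computer Science* 259, 2001.
- [HLŠ07] P. Høyer, T. Lee, R. Špalek. Negative weights make adversaries stronger. STOC 2007.
- [JKS10] R. Jain, H. Klauck, M. Santha. Optimal direct sum results for deterministic and randomized decision tree complexity. *Information Processing Letters* 110, 2010. arXiv:1004.0105.
- [KLL+26] C. Kayal, S. Laplante, É. Larroque, K. Prūsis, J. Vihrovs. Certification complexity of Boolean functions. arXiv:2609.26757.
- [KP70] S. Kwapień, A. Pełczyński. The main triangle projection in matrix spaces and its applications. *Studia Mathematica* 34, 1970.
- [LR13] T. Lee, J. Roland. A strong direct product theorem for quantum query complexity. *Computational Complexity* 22(2), 2013. arXiv:1104.4468.
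- [LS09] N. Linial, A. Shraibman. Lower bounds in communication complexity based on factorization norms. *Random Structures & Algorithms* 34(3), 2009.
- [MR13] L. Magnin, J. Roland. Explicit relation between all lower bound techniques for quantum query complexity. STACS 2013. arXiv:1209.2713.
- [NW99] A. Nayak, F. Wu. The quantum query complexity of approximating the median and related statistics. STOC 1999.
- [PP26] S. Pednekar, S. Podder. A general composition theorem for approximate degree. arXiv:2609.30139.
- [Rei11] B. Reichardt. Reflections for quantum query algorithms. SODA 2011.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
- [Špa08] R. Špalek. The multiplicative quantum adversary. CCC 2008. arXiv:quant-ph/0703237.

## A Proof of Lemma 16

Divide the $m=n^{13}$ instances into $H=n^{10}$ groups of size $n^3$.

An *attempt* runs the algorithm of Fact 9 on the first unfinished group, and then searches for a wrong answer with Grover's algorithm. Each call of the search reads one instance and uncomputes it, at a cost of $2n$ queries. With $O(\log n)$ repetitions and a check of each reported error, a correct list of answers is always accepted, and an incorrect list is accepted with probability at most $n^{-2}$. Acceptance finishes the group. One attempt costs
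$$O(n^3\mathsf Q(f)+n^{5/2}\log n)=O(n^3\mathsf Q(f))$$
queries.

Make at most $2H$ attempts. Conditioned on the past, each attempt is accepted with probability at least $2/3$, and is wrongly accepted with probability at most $n^{-2}$. By Chernoff bounds, except with probability $\exp(-\Omega(n^8))$, all groups finish and at most $4H/n^2$ of them contain errors. In that case at most $u=4m/n^2$ answers are wrong.

We correct these as in [BCWZ99]. For $j=u,u-1,\dots,1$, run exact Grover search on the assumption that exactly $j$ wrong answers remain. Check the returned instance and correct it if necessary. At most $j$ errors remain before step $j$, so none remain at the end. This costs
$$O\Big(n\sum_{j\le u}\sqrt{m/j}\Big)=O(n\sqrt{mu})=O(m)$$
queries. ∎

## B Proof of Lemma 19

Split the bits of $y$ into $w$ groups of size $q$. Each $S_e$ picks one uniformly random bit from each group, and each $b_e$ is a uniformly random sign. All choices are independent.

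For item (1), fix $I$ with $|I|=s\le r$, and reveal its $sw$ choices in order. Each repeats an earlier choice with conditional probability at most $r/q=1/256$. If there are at most $sw/4$ repeats, then at least $sw/2$ bits are chosen exactly once, and these belong to $S_I$. So $I$ violates (1) with probability at most $2^{sw}256^{-sw/4}=2^{-sw}$. The total failure probability is at most
$$\sum_{s\ge1}(|\mathcal E|2^{-w})^s\le1/3.$$

For item (2), fix $y$. By Hoeffding's inequality, a node has at least $3d/4$ satisfied equations with probability at most $e^{-d/8}$, independently of the other nodes. For large $d$, a union bound over $y$ and over sets of $K$ nodes gives failure probability at most
$$2^{wq}\big(2^{c+1}e^{-d/8}\big)^K\le2^{wq}e^{-dK/16}\le(2/e)^{wq}<1/3.$$
Both properties therefore hold for some choice of equations. ∎
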